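\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
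\newcommand{\e}{\epsilon}

\begin{document}
\title[Lattice counting]{Lattice counting on reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple Lie group $G$, and let $H$ be a
reductive subgroup which meets $\Gamma$ in a lattice. We count the orbit of
$\Gamma$ in the Riemannian balls of $G/H$ with a power saving error term.
The space need not be symmetric or spherical, $H$ need not be semisimple, and
$\Gamma$ need not be arithmetic or cocompact. We show that all but an
exponentially small proportion of the translates of the closed $H$-orbit in
$G/\Gamma$ equidistribute at an exponential rate. For algebraic $H$ we also
obtain a power saving for norm balls, in every embedding of $G/H$ by the
regular functions up to a sufficiently high degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a semisimple Lie group, $\Gamma\subset G$ a lattice and
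$H\subset G$ a reductive subgroup for which $\Gamma_H=\Gamma\cap H$ is a
lattice in $H$. The orbit $\Gamma z_0$ of the origin is discrete in $Z=G/H$.
The {\it lattice counting problem} asks whether the number of its points in a
large ball is proportional to the volume of the ball, up to an error which is
a smaller power of that volume.

For symmetric spaces the main term is due to Duke, Rudnick and Sarnak
\cite{DRS} and to Eskin and McMullen \cite{EM}, and general error terms are
given in \cite{BO} and \cite{GN}. The argument of \cite{EM} rests on a polar
decomposition $G=KAH$ which is compatible with the open orbits of the minimal
parabolic subgroups. Danielsen, Kr\"otz and Schlichtkrull \cite{DKS} found such
decompositions for the non-symmetric triple spaces $G_0^3/\diag(G_0)$ with
$G_0=\SO_e(n,1)$, and Kr\"otz, Sayag and Schlichtkrull \cite{KSS1,KSS2}
went on to obtain error terms on real spherical spaces of wavefront type.
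These spaces are rare. As noted in \cite{DKS}, a count of dimensions already
rules out $G=KAH$ for general triple spaces.

For general $H$ the main term was determined by Eskin, Mozes and Shah
\cite{EMS} under a non-focusing condition. Their proof uses Ratner's theorems
and gives no rate. Rates are available for totally geodesic submanifolds in
negative curvature \cite{PP}. For semisimple $H$ and congruence lattices they
can be extracted from the adelic theorems of \cite{EMMV} and \cite{ELMW}.

In Theorem \ref{thm tube} we solve the problem for all $(G,H,\Gamma)$, with
the balls defined by the Riemannian distance. Let $B(R)$ consist of the cosets
$gH$ for which the submanifold $gHK/K$ passes within distance $R$ of the
origin of $G/K$. Then
\begin{equation}\label{intro}
\#\big(\Gamma z_0\cap B(R)\big)=
\frac{\vol(H/\Gamma_H)}{\vol(G/\Gamma)}\,\vol B(R)\,\big(1+O(e^{-\delta R})\big)
\end{equation}
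with $\delta>0$. Geometrically, this counts the geodesic arcs from a point
which hit a totally geodesic submanifold of finite volume at a right angle, in
a locally symmetric space of finite volume and of any rank. It applies to
compact flats, and to the triple spaces of all semisimple groups. As far as we
know, no error term was previously available for general $H$, for any family
of balls.

Behind (\ref{intro}) is a statement about the translates of the closed orbit
$H\Gamma/\Gamma$ in $G/\Gamma$. On a general space they do not all
equidistribute. In Theorems \ref{thm translates} and \ref{thm count} we show,
under a mild non-degeneracy assumption, that they do so at an exponential rate
outside an exponentially small part of $B(R)$. The proof combines mixing with
an average along a nearly unipotent direction in the translated group, a
device which we take from Venkatesh \cite{V}. The place of the polar
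decomposition is taken by Proposition \ref{prop short}: up to a polynomial
factor, each ball in $Z$ is covered by a $K$-bi-invariant subset of $G$ of the
same volume.

The method allows other balls as well. When $Z$ is embedded in a representation
and $\Gamma$ is irreducible, it suffices that most points of norm at most $T$
are reached from $z_0$ by a matrix of norm at most $T^{1+\e}$. In Theorem
\ref{thm norm} we show that every affine homogeneous space has canonical
embeddings in which norm balls are counted with a power saving, for all
lattices. We do not obtain a rate for every embedding. Some condition is
needed, since even the main term can differ from the volume \cite{EMS}, but we
do not claim that ours is the weakest possible.

The last section returns to real spherical spaces. There all embeddings are
allowed in the wavefront case, and for cocompact lattices the exceptional
translates are confined to the walls of the compression cone.

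\section{Notation}

Let $G$ be a connected linear semisimple Lie group of dimension $n$, without
compact factors. We fix a Cartan decomposition $\gf=\kf\oplus\s$, the inner
product on $\gf$ derived from it and the Killing form, and a closed Weyl
chamber $\af^+$ in a maximal abelian subspace $\af\subset\s$. Define
$a(g)\in\af^+$ by $g\in K\exp(a(g))K$ and put
$$|g|=|a(g)|,\qquad \varrho(g)=2\rho(a(g)),\qquad D_t=\{g\in G\mid |g|\le t\},$$
where $\rho$ is the half sum of the positive roots with multiplicities.
The functions $|g|$ and $\varrho(g)$ are comparable, and multiplication by $x$
on either side moves $a(g)$ by at most $|x|$. In the coordinates
$K\exp(\af^+)K$ the Haar measure has density $O(e^{\varrho})$, and
\begin{equation}\label{shell}
\vol(KgD_1)\asymp e^{\varrho(g)}.
\end{equation}

Let $H\neq G$ be a closed subgroup with finitely many components which is
stable under the Cartan involution. Then $H=\exp(\hf\cap\s)(H\cap K)$. Put
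$Z=G/H$, $z_0=eH$ and
$$r(z)=\min\{|g|\mid gz_0=z\}.$$
Thus $r(gz_0)$ is the distance from $eK$ to the totally geodesic submanifold
$gHK/K$. Let $\qf$ be the orthocomplement of $\hf\cap\s$ in $\s$. By Mostow's
decomposition \cite{Mostow},
\begin{equation}\label{Mostow}
Z=K\exp(\qf)z_0,\qquad r(k\exp(\xi)z_0)=|\xi|\quad(k\in K,\ \xi\in\qf).
\end{equation}
Except in Theorem \ref{thm tube} we assume that
\begin{equation}\label{standing}
\text{$\hf$ contains no non-zero ideal of $\gf$ and lies in no proper ideal.}
\end{equation}
For simple $G$ this only excludes finite $H$.

Let $\Gamma\subset G$ be a lattice for which $\Gamma_H=\Gamma\cap H$ is a
lattice in $H$. We choose invariant measures with $dg=dz\,dh$ and put
$\kappa=\vol(H/\Gamma_H)/\vol(G/\Gamma)$. Let $m$ and $\mu$ be the invariant
probability measures on $X=G/\Gamma$ and on $H\Gamma/\Gamma\subset X$. For
$z=gz_0$ and a bounded function $\phi$ on $X$ we write
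$$\mu_z=g\mu,\qquad E_\phi(z)=\mu_z(\phi)-m(\phi).$$
A right invariant Riemannian metric on $G$ descends to $X$. We denote by
$U_\eta$ the ball of radius $\eta$ around $e\in G$, and by $d(y)$ the distance
from $y\in X$ to $e\Gamma$. Functions are real valued, and $\|\phi\|$ is the
sum of the supremum norm and the Lipschitz constant. The letters $C,c,\delta$
denote positive constants which may change from line to line.

Up to a finite covering, $X$ is a product of spaces $X_j=G_j/\Gamma_j$ with
$\Gamma_j$ irreducible. With $g_j$ the components of $g$ we put
$$|g|_\Gamma=\min_j|g_j|.$$
In particular $|g|_\Gamma=|g|$ if $\Gamma$ is irreducible.

We need two known estimates. The first is exponential mixing: if $\Gamma$ is
irreducible, then
\begin{equation}\label{mixing}
\Big|\int_X\phi(gy)\phi'(y)\,dm(y)-m(\phi)m(\phi')\Big|
\le Ce^{-\delta|g|}\|\phi\|\,\|\phi'\|.
\end{equation}
See \cite[\S3]{KM}, and \cite{KS} for the strong spectral gap of all
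irreducible lattices. The version for Lipschitz functions follows by smoothing
along $K$. The second is
\begin{equation}\label{tail}
\mu\{y\in X\mid d(y)>t\}\le Ce^{-ct}.
\end{equation}
Indeed, up to a finite covering, $H/\Gamma_H$ is fibered with compact fibers
over a finite volume quotient of a semisimple group without compact factors
(see \cite[Ch.~VIII]{Rag}). For the latter the estimate follows from reduction
theory \cite[\S5]{KM}.

\section{Translates of a closed orbit}

On a symmetric space, the measures $gx\mu$ and $g\mu$ are close to each other
when $x$ is small and $g$ is suitably chosen in its coset. This is the
wavefront lemma of \cite{EM}, and it is false in general. The following
theorem shows that $gx\mu$ is nevertheless close to $m$ for most $x$.

\begin{theorem}\label{thm translates}
There are $C,\delta>0$ such that
$$\int_{D_1}E_\phi(gxz_0)^2\,dx\le Ce^{-\delta|g|_\Gamma}\|\phi\|^2$$
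for all $g\in G$ and all bounded Lipschitz functions $\phi$ on $X$.
\end{theorem}

Functions and measures lift to finite coverings, and we only use the invariance
of $\mu$ under $\hf$. Hence we may assume in this section that $G=\prod G_j$
and $X=\prod X_j$. Let $I_j$ denote integration over $X_j$. Then
$$\phi-m(\phi)=\sum_{J\ne\emptyset}\phi_J,\qquad
\phi_J=\prod_{j\in J}(1-I_j)\prod_{j\notin J}I_j\,\phi,$$
and $\|\phi_J\|\le C\|\phi\|$. By applying (\ref{mixing}) in the variable from
$X_j$ and integrating over the others, we obtain
\begin{equation}\label{mixing J}
\Big|\int_X\phi_J(gy)\phi'(y)\,dm(y)\Big|\le
Ce^{-\delta|g_j|}\|\phi\|\,\|\phi'\|\qquad(j\in J).
\end{equation}
In particular, (\ref{mixing}) holds for every lattice if $|g|$ is replaced by
$|g|_\Gamma$.

Two lemmas are needed for the proof.

\begin{lemma}\label{thick}
Let $\nu$ be a probability measure on $X$ which satisfies {\rm(\ref{tail})},
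and let $f$ be a bounded Lipschitz function on $G\times X$, supported in
$D_2\times X$. Then
$$\Big|\iint f(x,gxy)\,d\nu(y)\,dx-\iint f(x,y)\,dm(y)\,dx\Big|
\le Ce^{-\delta|g|_\Gamma}\|f\|.$$
Here $C$ and $\delta$ depend on $\nu$ only through the constants in
{\rm(\ref{tail})}.
\end{lemma}

\begin{proof}
Put $t=|g|_\Gamma$. Consider first $f(x,y)=\omega(x)\phi(y)$, with $\omega$
supported in $D_3$. The image of $\omega(x)\,dx$ under $x\mapsto xy$ has a
density $\omega_y$ with respect to $m$. Write $y=u\Gamma$ with
$|u|\le Cd(y)$. The fibers of the map on $D_3$ have at most
$\#(\Gamma\cap D_{6+2|u|})\le Ce^{Cd(y)}$ elements, and hence
$\|\omega_y\|\le Ce^{Cd(y)}\|\omega\|$. Mixing gives
$$\Big|\int\omega(x)\phi(gxy)\,dx-m(\phi)\int\omega\Big|
\le C\min(1,e^{Cd(y)-\delta t})\,\|\omega\|\,\|\phi\|.$$
Integration against $\nu$ proves the lemma in this case.

In general, choose a partition of unity on $D_2$ by $O(\eta^{-n})$ functions
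$\omega_i\ge0$, each supported in a ball $U_\eta x_i$ and with
$\|\omega_i\|\le C/\eta$. The sum $\sum_i\omega_i(x)f(x_i,y)$ differs from
$f$ by $O(\eta\|f\|)$. The total error is therefore
$O((\eta+\eta^{-n-1}e^{-\delta t})\|f\|)$, and we take
$\eta=ce^{-\delta t/(n+2)}$.
\end{proof}

\begin{lemma}\label{near nilpotent}
Let $\xi\in\gf$, and assume that the eigenvalues of $\ad\xi$ have modulus at
most $1$. Then
$$\|\Ad(\exp\xi)\|\le C(1+|\xi|)^n\qquad\text{and}\qquad
|\xi|\le Ce^{C|\exp\xi|}.$$
\end{lemma}

\begin{proof}
Put $M=\ad\xi$. Interpolate $\exp$ at the eigenvalues of $M$, and $\log$ at
the eigenvalues of $e^M$, with multiplicities. This expresses each of the two
matrices as a polynomial in the other, of degree less than $n$. The
coefficients are bounded, since $\exp$ and $\log$ are holomorphic near the
closed unit disc and its image, respectively. Finally
$\|\Ad g\|\le e^{C|g|}$.
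\end{proof}

\begin{proof}[Proof of Theorem \ref{thm translates}]
We may assume that $\phi=\phi_J$, that $\|\phi\|=1$, and that $t=|g|_\Gamma$
is large. By (\ref{standing}) there exists $\zeta\in\hf$ with a non-zero
component in every simple ideal. We scale it so that the eigenvalues of
$\ad\zeta$ have modulus at most $1$. Let $\zeta_J$ be its component in
$\gf_J=\bigoplus_{j\in J}\gf_j$, and let $\Lambda\ge e^{ct}$ be the norm of
$\Ad g$ on $\gf_J$. Put
$$\xi(x)=\Lambda^{-1}\Ad(gx)\zeta_J.$$
This function of $x$ and its first derivatives are bounded on $D_2$, uniformly
in $g$.

We claim that for small $c>0$, again uniformly in $g$,
\begin{equation}\label{negative power}
\int_{D_2}|\xi(x)|^{-c}\,dx\le C.
\end{equation}
Indeed, $\xi(x)=T\Ad(x)\zeta_J$ with $T$ in the unit sphere of $\End(\gf_J)$.
The orbit of $\zeta_J$ spans $\gf_J$. Hence $|T\Ad(x)\zeta_J|^2$ is an analytic
function of $(T,x)$ which does not vanish identically in $x$ for any such $T$.
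The claim follows from the Weierstrass preparation theorem and compactness.

For $1\le L\le\Lambda$ define
$$\phi_x(y)=\frac1L\int_0^L\phi\big(\exp(s\xi(x))y\big)\,ds.$$
The measure $gx\mu$ is invariant under $\exp(\R\Ad(gx)\zeta)$, and $\phi$ is
invariant under $G_j$ for $j\notin J$. Hence
$(gx\mu)(\phi)=(gx\mu)(\phi_x)$. Since $m(\phi)=0$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{CS}
E_\phi(gxz_0)^2\le\int_X\phi_x(gxy)^2\,d\mu(y).
\end{equation}

The eigenvalues of $\ad\xi(x)$ have modulus at most $\Lambda^{-1}$. Thus Lemma
\ref{near nilpotent} applies to $s\xi(x)$ and to its components for
$|s|\le L$. Its first inequality shows that $(x,y)\mapsto\phi_x(y)$ has
Lipschitz norm $O(L^{n+1})$ on $D_2\times X$. Its second inequality, applied
to the largest component of $s\xi(x)$ and combined with (\ref{mixing J}),
gives
$$\Big|\int_X\phi\big(\exp(s\xi(x))y\big)\phi(y)\,dm(y)\Big|
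\le C(1+|s\xi(x)|)^{-c}.$$
We may take $c<1$, and then
\begin{equation}\label{ergodic}
\int_X\phi_x^2\,dm\le C\,(L|\xi(x)|)^{-c}.
\end{equation}

Let $\chi\ge0$ be a fixed smooth function which is supported in $D_2$ and equal
to $1$ on $D_1$. Apply Lemma \ref{thick} to $f(x,y)=\chi(x)\phi_x(y)^2$. By
(\ref{negative power}), (\ref{CS}) and (\ref{ergodic}),
$$\int_{D_1}E_\phi(gxz_0)^2\,dx\le C\big(L^{-c}+L^{n+1}e^{-\delta t}\big).$$
The theorem follows with $L=e^{\delta't}$ for a small $\delta'>0$.
\end{proof}

\begin{rmk}
The average over $x$ cannot be omitted. If $H$ is contained in a proper
subgroup $H'$ with $H'\Gamma$ closed, then $g\mu$ is supported on
$H'\Gamma/\Gamma$ for all $g\in H'$.
\end{rmk}

\section{Heights}

Theorem \ref{thm translates} concerns the Haar measure of $G$, whereas the
counting problem concerns the invariant measure of $Z$. The purpose of this
section is to compare the two on large balls.

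A {\it gauge} is a function on $G$ of the form
$$F(g)=\max_{\lambda\in\Delta}\lambda(a(g)),$$
where $\Delta\subset\af^*$ is a compact set of dominant elements, such that
$F(g)\ge c|g|$. An example is $F(g)=|g|$. We call an inner product on a real
representation $V$ {\it adapted} if $\kf$ acts by skew and $\s$ by symmetric
operators. If $\gf$ acts faithfully, the logarithm of the operator norm on $V$
is another example.

For an adapted inner product, $t\mapsto\log\|\exp(t\xi)v\|$ is convex for all
$\xi\in\s$ and $v\neq0$, as one sees by diagonalizing $\xi$. Each
$\lambda(a(g))$ with $\lambda$ dominant is a non-negative combination of
logarithms of operator norms. It follows that a gauge is subadditive, and that
$t\mapsto F(g\exp(t\xi))$ is convex for $\xi\in\s$. We put
$$r_F(z)=\min\{F(g)\mid gz_0=z\}.$$

\begin{definition}
A height is a proper function $\psi\colon Z\to\R$, bounded from below, with
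the following properties.
\begin{enumerate}
\item $|\psi(gz)-\psi(z)|\le C|g|$ for all $g$ and $z$.
\item If $\psi(z)\ge C$ and $0\le t\le1$, then $\psi(gz)\le\psi(z)-ct$ for
some $g\in D_t$.
\end{enumerate}
\end{definition}

We write $B_\psi(R)=\{z\mid\psi(z)\le R\}$. For $\psi=r_F$ and $\psi=r$ we
abbreviate this to $B_F(R)$ and $B(R)$.

\begin{lemma}\label{examples}
The function $r_F$ is a height for every gauge $F$. If $Z$ is identified with
a closed orbit $Gv$ in a representation with an adapted inner product, then
$\log\|z\|$ is a height.
\end{lemma}

\begin{proof}
Only (2) requires an argument. Let $z=k\exp(\xi)z_0$ with $\xi\in\s$ and
$|\xi|\ge1$. The element $g=k\exp(-t\xi/|\xi|)k^{-1}\in D_t$ moves $z$ to
$k\exp((1-t/|\xi|)\xi)z_0$. For $\psi=r_F$ we choose $\xi$ with
$F(\exp\xi)=r_F(z)$, and (2) follows from the homogeneity of $F$.

For $\psi(z)=\log\|z\|$ we choose $\xi\in\qf$ as in (\ref{Mostow}). By
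convexity,
$$\psi(gz)\le\psi(z)-t\,\frac{\psi(z)-\psi(z_0)}{|\xi|}.$$
The quotient increases along each ray in $\qf$. Since $\psi$ is proper, it is
at least $1/R_0$ on some sphere $|\xi|=R_0$, and hence also outside of it.
\end{proof}

The next lemma says that the balls are well rounded. The argument is the one
used for spheres in doubling metric spaces, see \cite{T}.

\begin{lemma}\label{round}
Let $\psi$ be a height. For large $R$ and $0<\eta\le1$,
$$\vol\big(B_\psi(R+\eta)\setminus B_\psi(R-\eta)\big)\le
C\eta^{c}\vol B_\psi(R).$$
In particular, $\vol B_\psi(R+s)\le Ce^{Cs}\vol B_\psi(R)$ for $s\ge0$.
\end{lemma}

\begin{proof}
Let $S(\eta)$ be the shell on the left, and let $\Sigma$ be the level set
$\psi=R-2\eta$. By (2) and continuity, $S(\eta)\subset D_{C\eta}\Sigma$. By
(1), if $c$ is small,
$$D_{c\eta}\Sigma\subset B_\psi(R-\eta)\setminus B_\psi(R-3\eta).$$
The set $D_{C\eta}$ is covered by a bounded number of left translates of
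$D_{c\eta}$. As the measure is invariant, we conclude that
$$\vol S(\eta)\le C\vol\big(B_\psi(R-\eta)\setminus B_\psi(R-3\eta)\big).$$
Hence $\vol S(1)\le C\vol B_\psi(R)$ and
$\vol S(3\eta)\ge(1+C^{-1})\vol S(\eta)$. The lemma follows by iteration.
\end{proof}

We come to the substitute for the polar decomposition. The projection from $G$
to $Z$ may contract the volume of $KgD_1$ by an exponential factor. We show
that, for a short representative $g$, the volume of this set is nevertheless
controlled by that of the ball in $Z$.

\begin{prop}\label{prop short}
Let $F$ be a gauge, let $R$ be large and let $z\in B_F(R)$. Choose $g$ with
$gz_0=z$ such that
$$\Phi(g)=F(g)+R^{-2}|g|^2$$
is minimal. Then
$$e^{\varrho(g)}\le CR^{2n}\vol B_F(R).$$
\end{prop}

\begin{proof}
Comparison with a representative which minimizes $F$ shows that
$\Phi(g)\le R+C$. Hence $|g|\le CR$. In this range, multiplication by a bounded
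element $x$ changes $\Phi$ by $O(|x|)$.

Let $\zeta\in\hf\cap\s$. As $G/K$ has non-positive curvature,
$t\mapsto|g\exp(t\zeta)|^2-t^2|\zeta|^2$ is convex. Since $F$ is convex along
the same curve and $g$ is minimal, we obtain
\begin{equation}\label{strong}
\Phi(g\exp\zeta)\ge\Phi(g)+R^{-2}|\zeta|^2.
\end{equation}

Put $\eta=cR^{-2}$ and $\mathcal C=KgU_\eta$. Let $g'=kgu\in\mathcal C$ and
$|\zeta|\le1$. Then
$$g'\exp\zeta=kg\exp(\zeta)\cdot\exp(-\zeta)u\exp(\zeta),$$
and the last product has size $O(\eta)$. If $c$ is small, it follows that
$$|\Phi(g'\exp\zeta)-\Phi(g\exp\zeta)|\le\tfrac13R^{-2}.$$
With $\zeta=0$ we see that $\Phi\le\Phi(g)+\frac13R^{-2}$ on $\mathcal C$.
On the other hand, (\ref{strong}) gives
$$\Phi(g'\exp\zeta)\ge\Phi(g)+\tfrac23R^{-2}$$
for $|\zeta|=1$. By convexity the same then holds for $|\zeta|\ge1$. As $\Phi$
is right $K$-invariant, we conclude that if $h\in H$ and both $g'$ and $g'h$
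belong to $\mathcal C$, then $|h|<1$.

The fibers of $\mathcal C\to Z$ thus have bounded volume in $H$. The image is
contained in $B_F(R+C)$, so by Lemma \ref{round}
$$\vol\mathcal C\le C\vol B_F(R).$$
Finally, $D_1$ is covered by $O(\eta^{-n})$ right translates of $U_\eta$. Hence
$\vol(KgD_1)\le CR^{2n}\vol\mathcal C$, and we apply (\ref{shell}).
\end{proof}

\section{Counting}

We can now state the main result. Let
$$h=\max\{\varrho(\exp\xi)\mid\xi\in\qf,\ |\xi|\le1\}.$$

\begin{theorem}\label{thm tube}
Let $\Gamma$ be any lattice in $G$, and let $H\ne G$ be any closed subgroup
with finitely many components which is stable under the Cartan involution and
meets $\Gamma$ in a lattice. There exists $\delta>0$ such that for each
$g\in G$
$$\#\big(g\Gamma z_0\cap B(R)\big)=\kappa\vol B(R)\,\big(1+O(e^{-\delta R})\big)
\qquad(R\to\infty).$$
Moreover, $\vol B(R)=e^{hR+O(\log R)}$.
\end{theorem}

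We shall deduce it from the following theorem, in which (\ref{standing}) is
again in force.

\begin{theorem}\label{thm count}
Let $F$ be a gauge, and assume that $F(g)=|g|$ or that $\Gamma$ is irreducible.
There exists $\e>0$ with the following property. Let $\psi$ be a height such
that $\psi-r_F$ is bounded from above and
\begin{equation}\label{tight}
\vol\big(B_\psi(R)\setminus B_F((1+\e)R)\big)\le Ce^{-cR}\vol B_\psi(R)
\end{equation}
for large $R$. Then there exists $\delta>0$ such that for large $R$
\begin{equation}\label{variance}
\int_{B_\psi(R)}E_\phi(z)^2\,dz\le Ce^{-\delta R}\|\phi\|^2\vol B_\psi(R),
\end{equation}
and such that for each $g\in G$
\begin{equation}\label{count}
\#\big(g\Gamma z_0\cap B_\psi(R)\big)=
\kappa\vol B_\psi(R)\,\big(1+O(e^{-\delta R})\big).
\end{equation}
In particular, this applies to $\psi=r_F$.
\end{theorem}

The first of the two lemmas below transfers Theorem \ref{thm translates} to
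$Z$. The second is needed for reducible lattices.

\begin{lemma}\label{transfer}
Let $\mathcal G\subset G$ be compact. Then
$$\vol(\mathcal Gz_0)\le C\vol(\mathcal GD_1),\qquad
\int_{\mathcal Gz_0}E_\phi^2\,dz\le
C\|\phi\|^2\int_{\mathcal GD_2}e^{-\delta|g|_\Gamma}\,dg,$$
with constants independent of $\mathcal G$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a function on $Z$. The fiber of $\mathcal GD_1$ over a point of
$\mathcal Gz_0$ contains a translate of $H\cap D_1$. Furthermore,
$\mathcal GD_1\subset\mathcal GD_2x$ for all $x\in D_1$. Hence
$$\int_{\mathcal Gz_0}f\,dz\le C\int_{\mathcal GD_1}f(gz_0)\,dg
\le C\int_{\mathcal GD_2}\int_{D_1}f(gxz_0)\,dx\,dg.$$
Take $f=1$ and $f=E_\phi^2$, and apply Theorem \ref{thm translates}.
\end{proof}

\begin{lemma}\label{balanced}
If $\xi\in\qf$ is a unit vector with $\varrho(\exp\xi)=h$, then $\xi$ has a
non-zero component in every simple ideal of $\gf$.
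\end{lemma}

\begin{proof}
Write $p(\xi)=\varrho(\exp\xi)$. Then $p(\xi)=\sum_ip_i(\xi_i)$, where the sum
is over the simple ideals and $p_i$ is a norm on $\s_i$. Suppose $\xi_i=0$.
There exists $\zeta\in\qf$ with $\zeta_i\ne0$, since otherwise $\hf$ would
contain $\s_i$ and the ideal it generates. For $t>0$, convexity in the other
components gives
$$p(\xi+t\zeta)+p(\xi-t\zeta)\ge2h+2t\,p_i(\zeta_i).$$
The left side is at most $h(|\xi+t\zeta|+|\xi-t\zeta|)=2h+O(t^2)$. This is a
contradiction for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm count}]
Let $\|\phi\|=1$. We first prove (\ref{variance}) for $\psi=r_F$.

Assume that $\Gamma$ is irreducible. By Proposition \ref{prop short} we have
$B_F(R)\subset\mathcal Gz_0$, where
$$\mathcal G=\{g\mid\varrho(g)\le M\},\qquad e^M=CR^{2n}\vol B_F(R).$$
Since $|g|_\Gamma=|g|\ge c\varrho(g)$, Lemma \ref{transfer} gives
$$\int_{B_F(R)}E_\phi^2\,dz\le Ce^{(1-\delta)M}.$$
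The same proposition, applied to a point with $r_F(z)=R$, shows that
$M\ge cR$. This proves (\ref{variance}).

Assume next that $F(g)=|g|$, with $\Gamma$ arbitrary. By (\ref{Mostow}) we have
$B(R)=\mathcal Gz_0$, where
$$\mathcal G=\{k\exp\xi\mid k\in K,\ \xi\in\qf,\ |\xi|\le R\}.$$
For $z=\exp(\xi)z_0$ the representative $\exp\xi$ minimizes $\Phi$. Hence
Proposition \ref{prop short} and Lemma \ref{transfer} give
\begin{equation}\label{growth}
cR^{-2n}e^{hR}\le\vol B(R)\le CR^ne^{hR}.
\end{equation}
With $\delta$ as in Lemma \ref{transfer}, put
$$h'=\max\{\varrho(\exp\xi)-\delta|\exp\xi|_\Gamma\mid\xi\in\qf,\ |\xi|\le1\}.$$
Then $h'<h$ by Lemma \ref{balanced} and compactness. For $g\in\mathcal GD_2$
the point $a(g)$ is within distance $2$ of some $a(\exp\xi)$ with $\xi\in\qf$
and $|\xi|\le R$. Therefore
$$\int_{B(R)}E_\phi^2\,dz\le CR^ne^{h'R},$$
and (\ref{variance}) follows from (\ref{growth}).

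Let $\delta_0$ be the exponent just obtained, and let $\psi$ be as in the
theorem. Then $B_F(R-C)\subset B_\psi(R)$. By Lemma \ref{round} for $r_F$,
$$\vol B_F((1+\e)R)\le Ce^{C_0\e R}\vol B_\psi(R),$$
where $C_0$ is independent of $\psi$ and $\e$. We take $\e=\delta_0/(2C_0)$.
The integral of $E_\phi^2$ over $B_F((1+\e)R)$ is then at most
$Ce^{-\delta_0R/2}\vol B_\psi(R)$. On the rest of $B_\psi(R)$ we use
$|E_\phi|\le2$ and (\ref{tight}). This proves (\ref{variance}).

It remains to count, which we do as in \cite{DRS} and \cite{EM}. Put
$$N_R(x\Gamma)=\#\big(x\Gamma z_0\cap B_\psi(R)\big).$$
Unfolding, followed by (\ref{variance}) and the Cauchy--Schwarz inequality,
gives for every Lipschitz function $\phi\ge0$ of compact support
\begin{align*}
\int_XN_R\,\phi\,dm&=\kappa\int_{B_\psi(R)}\mu_z(\phi)\,dz\\
&=\kappa\vol B_\psi(R)\,\big(m(\phi)+O(e^{-\delta R/2}\|\phi\|)\big).
\end{align*}
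Choose $\phi$ with support in $U_\eta g\Gamma$, with $m(\phi)=1$ and with
$\|\phi\|=O(\eta^{-n-1})$. On this support
$$N_{R-C\eta}\le N_R(g\Gamma)\le N_{R+C\eta}.$$
By Lemma \ref{round} the relative error in (\ref{count}) is thus
$O(\eta^c+\eta^{-n-1}e^{-\delta R/2})$. We take $\eta=e^{-\delta'R}$ with
$\delta'>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tube}]
Under (\ref{standing}) this is (\ref{count}) together with (\ref{growth}). We
reduce to that case in two steps, neither of which changes $\qf$ or $h$.

Suppose that $\hf$ contains a simple ideal of $\gf_j$. The corresponding normal
subgroup has dense orbits in $X_j$, and $H\Gamma$ is closed. Hence
$G_j\subset H$. We divide $G$, $H$ and $\Gamma$ by $G_j$, which changes neither
side of the formula. We may thus assume that $\hf$ contains no non-zero ideal.

Let $G'$ be the product of the simple factors to which $\hf$ projects
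trivially, and put $H'=H(K\cap G')$. This group satisfies (\ref{standing}). The
function $r$ on $Z$ is the pull-back of the corresponding function on $G/H'$.
As $H'/H$ is compact, $\Gamma_H$ is a lattice in $H'$, and hence it has finite
index in $\Gamma\cap H'$. Both sides of the formula for $H$ are equal to this
index times those for $H'$.
\end{proof}

\begin{rmk}
Let $Z=G_0^3/\diag(G_0)$ be a triple space, and let $\Gamma=\Gamma_0^3$.
Theorem \ref{thm tube} counts the triples $(p_1,p_2,p_3)$ of points in a
$\Gamma_0$-orbit in $G_0/K_0$, modulo $\Gamma_0$ and with the natural
multiplicities, for which
$$\min_{p}\sum_i\operatorname{dist}(p,p_i)^2\le R^2.$$
There is no restriction on the rank of $G_0$, and the number of factors can be
any integer $\ge2$.
\end{rmk}

\section{Norm balls}

In Diophantine problems the balls come from a norm on a representation. Assume
in this section that $G$ is the identity component of $\mathbf G(\R)$ and that
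$H=G\cap\mathbf H$, where $\mathbf H\subset\mathbf G$ are reductive algebraic
groups over $\R$.

For a representation $V$ of $\mathbf G$, let $\deg V$ be the largest length of
a weight of a complex Cartan subalgebra, with respect to the Killing form. Let
$\mathcal P_N$ be the sum of all subrepresentations of degree at most $N$ in
$\R[\mathbf G/\mathbf H]$, and let $V_N$ be its dual. This space is finite
dimensional. As $\mathbf G/\mathbf H$ is affine, evaluation identifies $Z$ with
a closed orbit in $V_N$ for large $N$. If $\mathbf G$ and $\mathbf H$ are
defined over $\Q$, then so is this embedding, because the Galois group
preserves the lengths of weights.

\begin{theorem}\label{thm norm}
Let $\Gamma$ be any lattice for which $\Gamma_H$ is a lattice in $H$. For all
sufficiently large $N$, and all adapted inner products on $V_N$, there exists
$\delta>0$ such that
\begin{equation}\label{norm count}
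\#\{z\in\Gamma z_0\mid\|z\|\le T\}=
\kappa\vol\{z\in Z\mid\|z\|\le T\}\,\big(1+O(T^{-\delta})\big).
\end{equation}
\end{theorem}

The proof depends on an approximation of the distance by algebraic heights, in
the spirit of the theorem of Kempf and Ness \cite{KN}.

\begin{lemma}\label{approx}
Let $\e>0$. If $N$ is sufficiently large, then the norm of $V_N$ satisfies
$$(1-\e)Nr(z)-C\le\log\|z\|\le Nr(z)+C\qquad(z\in Z).$$
\end{lemma}

\begin{proof}
The upper bound holds because $g$ has norm at most $e^{N|g|}$ on $V_N$. For the
lower bound we may replace $\e$ by a fixed multiple of it. Let $\xi\in\qf$ be
a unit vector. We shall find a representation $V$ of positive degree and an
$\mathbf H$-fixed vector $p\in V$ such that
\begin{equation}\label{fast}
\|\exp(t\xi)p\|\ge c\,e^{(1-C\e)t\deg V}\qquad(t\ge0),
\end{equation}
where $C$ depends only on $G$.

Choose $\af$ and $\af^+$ such that $-\xi\in\af^+$, and identify $\af^*$ with
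$\af$. The highest weights of the real $K$-spherical representations of
$\mathbf G$ lie in $\af^+$, and their directions are dense in it. Hence there
is such a representation $W$, with highest weight $\lambda$ and unit highest
weight vector $w$, for which
$$\deg W=|\lambda|\ge1/\e,\qquad\big|\lambda/|\lambda|+\xi\big|\le\e.$$
Let $\zeta\in\hf\cap\s$. The derivative of $\log\|\exp(t\zeta)w\|$ at $t=0$ is
$\langle\lambda,\zeta\rangle$. This has modulus at most $\e|\lambda||\zeta|$,
because $\zeta\perp\xi$. By convexity,
$$\|xw\|\ge e^{-\e|\lambda||x|}\qquad(x\in H).$$

Let $G$ act on $\End(\gf)$ by left multiplication, and let
$w'=\mathrm{id}^{\otimes l}$ in $W'=\End(\gf)^{\otimes l}$. Then
$\|xw'\|\ge e^{c_0l|x|}$, with $c_0>0$ depending only on $G$. We take
$l=\lceil\e|\lambda|/c_0\rceil$, so that $\deg W'\le C\e|\lambda|$. The
$H$-orbit of $u=w\otimes w'$ is then bounded away from $0$, and hence so is its
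$\mathbf H(\R)$-orbit. By the Hilbert--Mumford criterion over $\R$, due to
Birkes \cite{Birkes}, the vector $u$ is not in the null cone of $\mathbf H$.
Thus there is a real $\mathbf H$-invariant polynomial $p$, homogeneous of some
degree $k>0$, with $p(u)\ne0$.

Let $V$ be the space of all polynomials on $W\otimes W'$ which are homogeneous
of degree $k$. Then $\deg V\le k(1+C\e)|\lambda|$ and
$$|p(u)|\le C'\|\exp(t\xi)p\|\,\|\exp(t\xi)u\|^k
\le C''\|\exp(t\xi)p\|\,e^{-(1-C\e)k|\lambda|t}.$$
This proves (\ref{fast}).

The inequality (\ref{fast}) means that $p$ has a non-zero component in the
eigenspaces of $\xi$ with eigenvalue at least $(1-C\e)\deg V$. By the
continuity of spectral projections it therefore holds, with $2C$ in place of
$C$, uniformly on a neighborhood of $\xi$. Finitely many pairs $(V_i,p_i)$ thus
suffice for the whole unit sphere of $\qf$. Put
$n_i=\lfloor N/\deg V_i\rfloor$. The matrix coefficients of
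$p_i^{\otimes n_i}$ belong to $\mathcal P_N$, and hence
$$\|gp_i\|^{n_i}\le C'\|gz_0\|\qquad(g\in G).$$
For large $N$ we have $n_i\deg V_i\ge(1-\e)N$ for all $i$. The lower bound now
follows from (\ref{Mostow}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm norm}]
Let $\e$ be the number which Theorem \ref{thm count} provides for $F(g)=|g|$.
It does not depend on $N$. By Lemma \ref{examples} the function
$\psi(z)=N^{-1}\log\|z\|$ is a height. By Lemma \ref{approx}, $\psi-r$ is
bounded from above, and if $N$ is sufficiently large then
$B_\psi(R)\subset B((1+\e)R)$ for large $R$. Hence (\ref{tight}) holds, and we
apply (\ref{count}).
\end{proof}

\section{Real spherical spaces}

We keep the assumption that $G$ and $H$ are algebraic. Let $P=MAN$ be the
minimal parabolic subgroup attached to $\af^+$, and put $\af^-=-\af^+$. The
space $Z$ is called {\it real spherical} if $P$ has an open orbit on it. In
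that case it is shown in \cite{KKSS} that
\begin{equation}\label{polar}
Z=\Omega\exp(\af_Z^-)\mathcal Wz_0,
\end{equation}
where $\Omega\subset G$ is compact, $\mathcal W\subset G$ is finite, and
$Pwz_0$ is open for all $w\in\mathcal W$. Here $\af_Z^-\supset\af^-$ is the
compression cone, which we regard as a closed convex cone in $\af$. The
subalgebras $\Ad(aw)\hf$, with $a\in\exp\af_Z^-$ and $w\in\mathcal W$, lie in a
compact set of subspaces $\hf'$ which satisfy $\hf'+\pf=\gf$ (see
\cite[\S3]{KKS}). If $Z$ is of {\it wavefront} type, then (\ref{polar}) holds
with $\af^-$ in place of $\af_Z^-$.

In the wavefront case the condition of Theorem \ref{thm count} is automatic.
For earlier error terms on these spaces see \cite{KSS1,KSS2}.

\begin{cor}\label{cor wavefront}
Let $Z$ be of wavefront type and let $\Gamma$ be irreducible. Then
{\rm(\ref{norm count})} holds for every realization of $Z$ as a closed orbit
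$Gv$ in a representation $V$ with an adapted inner product.
\end{cor}

\begin{proof}
We may assume that $Gv$ spans $V$. Then $\gf$ acts faithfully by
(\ref{standing}), and the logarithm $F$ of the operator norm is a gauge. The
height $\psi(z)=\log\|z\|$ satisfies $\psi\le r_F+C$.

Let $v'\neq0$ be the component of $v$ in an irreducible summand $V'$ of an
orthogonal decomposition of $V$, and let $w\in\mathcal W$. If $wv'$ belonged to
$\nf V'$, then so would $Pwv'$. Since $Pwz_0$ is open, so would $Gv'$, which is
impossible. Hence $wv'$ has a non-zero component in the lowest weight space of
$V'$. It follows that $\|awv\|\ge ce^{F(a)}$ for $a\in\exp\af^-$. By
(\ref{polar}) we obtain $r_F\le\psi+C$, which implies (\ref{tight}).
\end{proof}

Without the wavefront property we can still locate the exceptional translates.

\begin{prop}\label{prop pointwise}
Let $Z$ be real spherical and let $\Gamma$ be cocompact. Let $z=\omega awz_0$
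as in {\rm(\ref{polar})}, and assume that the ball of radius $s$ around
$\log a$ is contained in $\af_Z^-$. Then
$$|E_\phi(z)|\le Ce^{-\delta s}\|\phi\|.$$
\end{prop}

\begin{proof}
We may assume that $\omega=e$ and $\|\phi\|=1$. Fix a unit vector $Y$ in the
interior of $\af^-$, and put $b=\exp(sY)$. Then $|b|_\Gamma\ge cs$ and
$b^{-1}a\in\exp\af_Z^-$. Let $z'=b^{-1}z$, and let $\hf'$ be its isotropy
algebra.

Since $\hf'+\pf=\gf$ holds uniformly, each $x\in U_\eta$ with $\eta$ small can
be written as $x=p\exp\zeta$ with $\zeta\in\hf'$ and $p\in P\cap U_{C\eta}$.
The operator $\Ad b$ does not expand $\pf$. Hence
$bxz'=bpb^{-1}z\in U_{C\eta}z$, and
$$E_\phi(bxz')=E_\phi(z)+O(\eta)\qquad(x\in U_\eta).$$
Average this against a function $\chi\ge0$ on $U_\eta$ with integral $1$ and
$\|\chi\|=O(\eta^{-n-1})$. As $X$ is compact, Lemma \ref{thick} applies to
$\nu=\mu_{z'}$ with constants independent of $z'$. We obtain
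$E_\phi(z)=O(\eta+\eta^{-n-1}e^{-\delta s})$, and choose $\eta$ as before.
\end{proof}

Thus on a real spherical space with a cocompact lattice, an exponential rate
can fail only along rays in the boundary of the compression cone. On an
arbitrary reductive space, Theorem \ref{thm count} shows that the exceptional
translates occupy an exponentially small part of each Riemannian ball.

\end{document}
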